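\documentclass[a4paper,oneside,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\tr{\mathrm{tr}}
\newcommand\Var{\mathrm{Var}}
\newcommand\Cov{\mathrm{Cov}}
\newcommand\op{\mathrm{op}}
\newcommand\veps{\varepsilon}
\newcommand\C{\mathcal{C}}
\newcommand\G{\mathcal{G}}
\newcommand\Sk{\mathcal{S}}
\newcommand\av[1]{\left\langle #1\right\rangle}
\swapnumbers
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}

\title{The lower tail of traces of Wigner matrices\\ with unimodal entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
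We find the exponential rate, at speed $N^2$, of the probability that an even moment of the spectral measure of a Wigner matrix falls below its typical value. The level is arbitrary, and the entries may follow any symmetric unimodal law. No moment, smoothness or log-concavity assumption is made. In general the rate is given by a variational problem over variance profiles. We solve this problem for a class containing the densities proportional to $e^{-|y|^\alpha}$, for every $\alpha>0$, and the Student laws. The results hold for the trace of any even convex function of the matrix.

\section{Introduction and main results}

Let $X$ be a Wigner matrix of size $N$, and write $X_N=X/\sqrt N$ and $\tr_N=N^{-1}\tr$. If the entries have variance one and finite moments, and $p\ge4$ is even, then $\tr_NX_N^p$ converges to the Catalan number $C_{p/2}$. The two tails of this random variable have different origins. One eigenvalue of order $N^{1/p}$ is enough to increase the trace. Augeri \cite{Aug1} analysed this mechanism and obtained large deviations principles with speed $N^{1+2/p}$ for Gaussian entries, and with speed $N^{\alpha(1/2+1/p)}$ for entries with tails $e^{-ct^\alpha}$, $\alpha<2$. Sharp sub-Gaussian entries were treated in \cite{Aug2}. All these rate functions are infinite below $C_{p/2}$. To decrease the trace, a positive fraction of the eigenvalues has to move, and the relevant speed is $N^2$.

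For Gaussian entries, deviations at speed $N^2$ are described by the theorem of Ben Arous and Guionnet \cite{BG}, which uses the joint density of the eigenvalues. Finding rates at this speed for other entries is a well-known problem, see \cite{Gui} and the introduction of \cite{Aug3}. The large deviations principles for the spectral measure proved by Bordenave and Caputo \cite{BC} for heavy tails, and by Augeri \cite{Aug3} for sparse matrices, have speeds $o(N^2)$. There a deviation is produced by a few large entries or by a change of the variances. At speed $N^2$ it also pays to correlate all the entries with each other, and the cost of these correlations has to be computed.

The closest earlier work that we know is the non-rigorous study by Cugliandolo, Kurchan, Parisi and Ritort \cite{CKPR} of $\pm1$ matrices with a quartic energy. They found that the free energy agrees with that of a rotationally invariant model at high temperature, and that the agreement breaks down at low temperature, where the matrix crystallizes. Here we determine the whole lower tail, far from the typical value as well as near it, for all symmetric unimodal entries.

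\subsection{Main results}

\begin{Def}
A probability measure $\nu$ on $\RR$ is \emph{symmetric unimodal} if it is the sum of a multiple of $\delta_0$ and of a measure with an even density which is non-increasing on $(0,\infty)$. A \emph{Wigner matrix with unimodal entries} is a real symmetric matrix $X$ with independent entries on and above the diagonal, such that the $X_{i,j}$, $i<j$, have such a law $\nu$ and the $X_{i,i}$ have a common arbitrary law. These laws do not depend on $N$.
\end{Def}

This includes heavy tails, infinite variance, and matrices diluted by deleting each entry with a fixed probability. For $\lambda\ge0$ and $s,u>0$ we set
$$\ell(\lambda)=\log\int e^{-\lambda y^2}d\nu(y),\quad \Lambda(s)=\sup_{\lambda\ge0}\{-\lambda s-\ell(\lambda)\},\quad h(u)=\tfrac12(u-1-\log u).$$
Thus $\Lambda$ is the Cram\'er function for the lower deviations of $X_{1,2}^2$, and $h$ is the Cram\'er function of the square of a standard Gaussian variable.

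Let $\Sk_k$ be the set of symmetric $k\times k$ matrices with positive entries. Operations on such matrices are entrywise, and $\av{s}=k^{-2}\sum_{a,b}s_{a,b}$. An \emph{equipartition} is a partition $I_1,\dots,I_k$ of $\{1,\dots,N\}$ into classes whose sizes differ by at most one. For $v\in\Sk_k$, let $G^v$ be the symmetric matrix with zero diagonal and independent centered Gaussian entries above it, of variance $v_{a,b}$ on $I_a\times I_b$.

\begin{The}\label{main}
Let $f:\RR\to\RR$ be even and convex, and let $x>f(0)$. For every $v\in\Sk_k$ the limit
$$\G(v)=-\lim_{N\to\infty}\frac2{N^2}\log\PP\big(\tr_Nf(G^v_N)\le x\big)$$
exists. For every Wigner matrix $X$ with unimodal entries,
$$\lim_{N\to\infty}\frac2{N^2}\log\PP\big(\tr_Nf(X_N)\le x\big)=-J(x),$$
where
\begin{equation}\label{J}
J(x)=\inf_{k\ge1}\ \inf_{s\in\Sk_k}\ \sup_{v\in\Sk_k}\Big\{\G(v)+\av{\Lambda(s)-h(s/v)}\Big\}.
\end{equation}
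\end{The}

The matrix $s$ is the variance profile adopted by $X$. The law of the entries appears only through the cost $\av{\Lambda(s)}$ of this profile. The cost of the correlations is
$$D(s)=\sup_{v\in\Sk_k}\{\G(v)-\av{h(s/v)}\},$$
and it is the same for all laws. Under one more condition, which still allows heavy tails, the optimal profile is constant. Write $m_2(\mu)=\int y^2d\mu$ and $\Sigma(\mu)=\iint\log|y-y'|\,d\mu(y)d\mu(y')$.

\begin{The}\label{explicit}
Assume in addition that $t\mapsto\ell(e^t)$ is concave. This holds if $\nu$ has a density $\varphi$ such that $t\mapsto\log\varphi(e^t)$ is concave. Then
$$J(x)=\inf\Big\{\Lambda(m_2(\mu))+\frac12\log m_2(\mu)-\Sigma(\mu)-\frac14\ :\ \int f\,d\mu\le x\Big\},$$
where $\mu$ ranges over the probability measures with $0<m_2(\mu)<\infty$. For $f(y)=y^4$,
\begin{equation}\label{quartic}
J(x)=\min_{0\le\tau\le1/3}\Big\{\Lambda\Big((1+\tau)\sqrt{\tfrac{x}{2+3\tau}}\Big)+\frac12\log(1+\tau)-\frac\tau2+\frac{3\tau^2}8\Big\}.
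\end{equation}
\end{The}

\begin{Rem}
Theorem \ref{explicit} applies to the densities proportional to $e^{-a|y|^\alpha}$ for all $\alpha>0$, and to $(1+y^2)^{-\gamma}$ for all $\gamma>1/2$. For $\alpha<2$ the upper tail is given by \cite{Aug1}, so both tails of the even traces are now known for these matrices.
\end{Rem}

\begin{Rem}
The speed $N^2$ is the right one. Let $\kappa^2\in(0,\infty]$ be the variance of $\nu$. Then $J(x)>0$ whenever $x<\int f(\kappa y)d\mu_{sc}(y)$, where $\mu_{sc}$ is the semicircle law. Indeed, the proof of Lemma \ref{reduc} shows that the probability increases when $\nu$ is replaced by a suitable bounded law with variance close to $\kappa^2$. The concentration inequality of \cite{GZ} then applies to a Lipschitz convex minorant of $f$.
\end{Rem}

\begin{Rem}
Some assumption on the shape of $\nu$ is needed. For Rademacher entries and $f(y)=y^4$, the formula of Theorem \ref{explicit} diverges as $x\downarrow1$, whereas a symmetric Hadamard matrix has probability $2^{-N(N+1)/2}$. We do not settle the Rademacher case, nor do we prove a full large deviations principle for the spectral measure. We also do not know whether $k>1$ is ever needed in \eqref{J}.
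\end{Rem}

\section{Reductions}

\subsection{Heuristics and outline of proof}

A symmetric unimodal law is a mixture of even log-concave laws. We condition on the component from which each entry is drawn, as in \cite{Kan,ENT}. This leaves a log-concave measure, but one whose entries have arbitrary, unequal laws. Since we then average over exponentially many patterns of laws, we must understand every pattern, not only the typical ones.

In section \ref{logconcave} we show that, whatever the pattern, the constraint acts on a single entry as a Gaussian weight $e^{-\lambda_{i,j}y^2}$. The law of that entry can therefore be replaced by the Gaussian law which has the same variance under this weight. This is the approximation called expectation consistency in \cite{OW}.

In section \ref{Gaussian} we show that the array $(\lambda_{i,j})$ is always close to one which is constant on a bounded number of blocks. Hence no pattern gains anything from its fine structure. There are only $e^{O(N)}$ partitions into blocks, so we can average over the patterns in section \ref{unimodal}. Regular partitions play a similar role in \cite{CV,Aug3}. Theorem \ref{explicit} is proved in section \ref{comput}.

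\subsection{Notation and convexity inequalities}

Replacing $f$ by $(f-f(0))/(x-f(0))$, we assume $f(0)=0$ and $x=1$. Let $E$ be the set of pairs $i<j$, and $n=|E|\sim N^2/2$. We identify $z\in\RR^E$ with a symmetric matrix with zero diagonal, and set $z_N=z/\sqrt N$. The set
$$K=\{z\in\RR^E:\tr_Nf(z_N)\le1\}$$
is convex and symmetric. It contains $\{\|z_N\|_\op\le r\}$, where $r>0$ is such that $f(r)\le1$. The Euclidean norm is $|z|$.

For an array $c\in\RR^E$ we write
$$\av c=\frac1n\sum_ec_e,\qquad\|c\|^2=\av{c^2},\qquad\|c\|_\square=\frac1{N^2}\max_{A,B}\Big|\sum_{i\in A,\,j\in B}c_{i,j}\Big|.$$
A partition of $\{1,\dots,N\}$ splits $E$ into blocks. A \emph{step array} is an array constant on blocks, and $\bar c$ is the step array of the block averages of $c$. Given an equipartition, an element of $\Sk_k$ defines a step array, and the two meanings of $\av\cdot$ agree up to $O(1/N)$.

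We use the weak regularity lemma of Frieze and Kannan in the following form (see \cite[Chapter 9]{Lov}). Given $\delta>0$ and $k_0$, there is $k$ with this property for $N$ large. For any two arrays bounded by one, every equipartition with $k_0$ classes is refined by one with $k$ classes for which both arrays satisfy $\|c-\bar c\|_\square\le\delta$.

We denote by $\gamma_v$ the centered product Gaussian measure on $\RR^E$ with variances $v_e$. Three facts on log-concave measures will be used.

\smallskip
(A) Let $z$ have law $\rho$, a product of even log-concave laws, $\delta_0$ being allowed. By Pr\'ekopa's theorem, $\PP(\tr_Nf(z_N+M)\le1)$ is an even log-concave function of the symmetric matrix $M$. Hence it is maximal at $M=0$ and non-increasing along rays. The same holds for any even convex function in place of $f$. Moreover $\rho(tK)\le t^n\rho(K)$ for $t\ge1$.

\smallskip
(B) A probability measure $e^{-\Phi}dz$ with $\nabla^2\Phi\ge L^{-1}$ satisfies Poincar\'e and logarithmic Sobolev inequalities with constants of order $L$ (see \cite{BGL}). If it is also even, then $\langle u,zu\rangle$ is centered and sub-Gaussian for each unit vector $u$. A net argument gives $\|z_N\|_\op\le R$ with probability at least $1-e^{-N}$, where $R\ge r$ depends only on $L$ and $r$.

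\smallskip
(C) If $g$ is even and log-concave, then $u\mapsto\log\int g\,d\gamma_{e^u}$ is concave on $\RR^E$. This is the (B)-inequality of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}. In standardized coordinates, the second derivative in the direction $u$ is $\frac14\Var(\sum u_ez_e^2)-\frac12\EE\sum u_e^2z_e^2$. It is non-positive by their inequality $\Var\,\phi\le\frac12\EE|\nabla\phi|^2$, valid for even $\phi$ under any even measure which is log-concave relative to the standard Gaussian measure.

\subsection{Smoothing the entries}

For $L\ge2$, let $\C_L$ be the set of even $C^3$ functions $W$ with $L^{-1}\le W''\le L$ and $|W'''|\le L$. We call $W$ \emph{normalized} if $\int e^{-W}=1$. Set
$$\ell_W(\lambda)=\log\int e^{-W(y)-\lambda y^2}dy,\qquad s_W(\lambda)=-\ell_W'(\lambda).$$
So $s_W(\lambda)$ is the variance of the probability measure $\rho_{W,\lambda}$ proportional to $e^{-W-\lambda y^2}dy$. Since $W'(y)/y\in[L^{-1},L]$, an integration by parts gives
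\begin{equation}\label{range}
L^{-1}\le\frac1{s_W(\lambda)}-2\lambda\le L.
\end{equation}

If $t\mapsto\log\varphi(e^t)$ is concave, then $t\mapsto\log\int_0^\infty e^{-e^ty^2}\varphi(y)dy$ is concave, by Pr\'ekopa's theorem in the variable $\log y$. This proves the sufficient condition stated in Theorem \ref{explicit}. Applied to $\varphi=e^{-W}$, it gives
\begin{equation}\label{B1}
\ell_W(\lambda e^{-u})\le\ell_W(\lambda)+u\lambda s_W(\lambda)\qquad(\lambda\ge0,\ u\in\RR).
\end{equation}

By Khintchine's theorem, $\nu$ is the law of $\sigma U_0$, where $U_0$ is uniform on $[-1,1]$ and the scale $\sigma\ge0$ is independent of $U_0$. It follows that
\begin{equation}\label{mono}
\lambda\mapsto\sqrt\lambda\,e^{\ell(\lambda)}\ \text{ is non-decreasing},
\end{equation}
since this is true for each value of $\sigma$. In particular $-\ell'(\lambda)\le1/(2\lambda)$, and the supremum defining $\Lambda(s)$ is attained in $[0,1/(2s)]$.

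\begin{Lem}\label{reduc}
Setting the diagonal of $X$ to zero changes $\log\PP(\tr_Nf(X_N)\le1)$ by $o(n)$. Moreover, it suffices to prove the second assertion of Theorem \ref{main} when $\nu=\int e^{-W_\sigma(y)}dy\;m(d\sigma)$ is a mixture of normalized elements of some $\C_L$.
\end{Lem}

\begin{proof}
Conditionally on the scales, (A) shows that a zero diagonal gives the largest probability. Conversely, with probability at least $2^{-N}$ the diagonal is bounded by a constant $B$. It is then enough that the off-diagonal part lies in $(1-B/(r\sqrt N))K$, and by (A) this costs a factor $e^{-o(n)}$.

Let $q=\PP(\sigma\le M)>0$, and let $\nu_M$ be the law of $\sigma U_0$ given $\sigma\le M$. By (A), the conditional probability of $K$ is non-increasing in each scale. Therefore
$$\nu^{\otimes E}(K)\le\nu_M^{\otimes E}(K)\le q^{-n}\nu^{\otimes E}(K).$$
Let $\nu'$ be the convolution of $\nu_M$ with the centered Gaussian law of variance $\tau^2$. With probability at least $1/2$, the added Gaussian matrix has normalized operator norm at most $3\tau$, and so lies in $(3\tau/r)K$. Hence, by (A),
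$$\nu'^{\otimes E}(K)\le\nu_M^{\otimes E}(K)\le2(1+3\tau/r)^n\nu'^{\otimes E}(K).$$

Next, $\ell_{\nu'}\le\ell_{\nu_M}\le\ell_\nu-\log q$, so that $J_{\nu'}\ge J_\nu+\log q$. As $M\to\infty$ and $\tau\to0$, we have $\ell_{\nu'}\to\ell_\nu$ locally uniformly. By \eqref{mono}, $\Lambda_{\nu'}(s)\to\Lambda_\nu(s)$ for each $s>0$. Thus $\limsup J_{\nu'}\le J_\nu$, and $J_{\nu'}\to J_\nu$.

Finally, let $e^{-W_\sigma}$ be the density of $\sigma U_0$ plus the Gaussian variable, for $\sigma\le M$. Then $W_\sigma''(y)=\tau^{-2}-\tau^{-4}\Var\,Y$, where $Y$ is a Gaussian variable with mean $y$ and variance $\tau^2$ conditioned to lie in $[-\sigma,\sigma]$. The variance of $Y$ is continuous in $(\sigma,y)$ and less than $\tau^2$. It tends to zero as $\sigma\to0$ or $|y|\to\infty$, so it is bounded away from $\tau^2$. The third derivative of $W_\sigma$ is a multiple of the third cumulant of $Y$, which is bounded. Hence all the $W_\sigma$ belong to one class $\C_L$.
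\end{proof}

\subsection{Smoothing the constraint}

Fix $L$ and $\delta\in(0,1)$. Choose an even convex function $V$ with $V''\in C_c^\infty$ such that $V\le f-\delta/2$ on $\RR$ and $V\ge f-\delta$ on $[-R,R]$. Choose a convex function $\Psi$ with $\Psi''\in C^\infty_c$ which vanishes on $(-\infty,1]$ and satisfies $\Psi(1+\delta)\ge1+\log(R/r)$. Set
$$T(z)=N\tr V(z_N),\qquad U(z)=N^2\Psi\big(T(z)/N^2\big).$$
The function $U$ is convex and even, and it vanishes on $K$. It is invariant under permutations of the indices and under the \emph{sign changes} $z_{i,j}\mapsto\epsilon_i\epsilon_jz_{i,j}$, where $\epsilon\in\{\pm1\}^N$.

From now on, $C$ denotes constants which may depend on $L$, $V$ and $\Psi$, and all terms $o(1)$ are uniform over the arrays involved. The first two differentials of $M\mapsto V'(M)$ are bounded for the Hilbert--Schmidt norm, by Fourier inversion and Duhamel's formula. Since $\partial_eT=2\sqrt N\,V'(z_N)_e$, we get $|\nabla T|\le CN$, $\|\nabla^2T\|\le C$ and $\|\nabla^3T\|\le CN^{-1/2}$, for the norms of multilinear forms. The chain rule gives
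\begin{equation}\label{deriv}
0\le\nabla^2U\le C,\qquad\|\nabla^3U\|\le CN^{-1/2}.
\end{equation}

For $W=(W_e)\in\C_L^E$, set
$$F(W)=\frac1n\log\int e^{-U(z)-\sum_eW_e(z_e)}dz,$$
and let $\pi_W$ be the corresponding probability measure. When $e^{-\sum W_e}dz=\gamma_v$ we write $F(v)$, $\pi_v$ and $\ell_v(\lambda)=-\frac12\log(1+2\lambda v)$.

\begin{Lem}\label{soft}
Let $W\in\C_L^E$ be normalized, and let $\rho=e^{-\sum W_e}dz$. Then $\pi_W((1+2\delta)K)=1-o(1)$, and for $N$ large,
$$\frac1n\log\rho(K)\le F(W)\le\frac1n\log\rho(K)+3\delta.$$
\end{Lem}

\begin{proof}
By (A) and (B), $\rho(K)\ge\frac12(r/R)^n$. Hence
$$\pi_W\big(\tr_NV(z_N)>1+\delta\big)\le e^{-N^2\Psi(1+\delta)}/\rho(K)=o(1).$$
By (B), $\pi_W(\|z_N\|_\op>R)=o(1)$. Outside these two events $\tr_Nf(z_N)\le1+2\delta$, so $z\in(1+2\delta)K$ by convexity. Thus $\rho(K)\le\int e^{-U}d\rho\le2\rho((1+2\delta)K)$, and we conclude with (A).
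\end{proof}

\section{The case of log-concave entries}\label{logconcave}

The results of this section and the next use only the form of $U$. They therefore hold, with the same $U$, for $\C_{2L}$ in place of $\C_L$.

\subsection{The law of one entry}

For $W\in\C_L^E$ and $e\in E$, define
$$\psi_e(y)=-\log\int e^{-U(z)-\sum_{e'\ne e}W_{e'}(z_{e'})}\prod_{e'\ne e}dz_{e'},\qquad\text{with }z_e=y.$$
This function does not depend on $W_e$. The next proposition says that it is asymptotically quadratic. The proof is a second order Poincar\'e argument in the spirit of \cite{Ch2}, in which the sign changes provide the required delocalization.

\begin{Pro}\label{cavity}
The function $\psi_e$ is even, $0\le\psi_e''\le C$, and $\sup_y|\psi_e'''(y)|=o(1)$.
\end{Pro}

\begin{proof}
Changing the sign of one endpoint of $e$ shows that $\psi_e$ is even. It is convex by Pr\'ekopa's theorem. Fix $y$, let $e^{-\Phi}$ be the conditional law of the other entries given $z_e=y$, and set $\theta=\partial_eU$. Under this law,
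$$\psi_e''=\EE\,\partial_e\theta-\Var\,\theta,\qquad\psi_e'''=\EE\,\partial_e^2\theta-3\Cov(\partial_e\theta,\theta)+\EE(\theta-\EE\theta)^3.$$
By \eqref{deriv} and (B), we have $\psi_e''\le C$ and $\Var\,\theta\le C$, and the first two terms of $\psi_e'''$ are $O(N^{-1/2})$. It remains to bound the third cumulant of $\theta$.

Let $dZ_t=-\nabla\Phi(Z_t)dt+\sqrt2\,dB_t$ be the stationary Langevin process, and define $w_t$ by
$$\dot w_t=-\nabla^2\Phi(Z_t)w_t,\qquad w_0=\nabla\theta(Z_0).$$
Then $|w_t|\le Ce^{-t/L}$. If $P_t$ is the semigroup of $Z$, we have $\Cov(g,\theta)=\int_0^\infty\EE\langle\nabla g,\nabla P_t\theta\rangle dt$. With $g=(\theta-\EE\theta)^2$, this reads
$$\EE(\theta-\EE\theta)^3=2\int_0^\infty\Cov\big(\theta(Z_0),Q_t\big)dt,\qquad Q_t=\langle w_t,\nabla\theta(Z_t)\rangle.$$
As $|Q_t|\le Ce^{-t/L}$, it suffices to prove that $\Var\,Q_t=o(1)$ on each bounded interval $[0,t_0]$. In the rest of the proof, $C$ may depend on $t_0$.

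We regard $w_t$ as a function of $(Z_0,B)$. The law of this pair satisfies a logarithmic Sobolev inequality with constant $C$, for the Euclidean norm on $Z_0$ and the Cameron--Martin norm on $B$. Since $\Phi$ is convex, a variation of $(Z_0,B)$ of norm one produces a variation $Z'_t$ of $Z_t$ with $|Z_t'|\le C$. The variation $w'_t$ of $w_t$ satisfies $|w_0'|\le CN^{-1/2}$ and
$$\dot w_t'=-\nabla^2\Phi(Z_t)w_t'-\nabla^3\Phi(Z_t)(Z_t',w_t,\cdot).$$
The third derivative of $\sum W_{e'}$ is diagonal, so by \eqref{deriv} the last vector has norm at most $C(|w_t|_\infty+N^{-1/2})$. Therefore
$$|w_t'|\le\Xi_t:=C\Big(N^{-1/2}+\int_0^t|w_u|_\infty du\Big).$$

Let $e'\ne e$. Changing the sign of an endpoint of $e'$ which is not in $e$ preserves $\Phi$ and $\theta$, and reverses the coordinate $e'$. Hence the coordinate $w_{t,e'}$ is centered. The logarithmic Sobolev inequality implies $\|g-\EE g\|_{L^q}\le C\sqrt q\,\|\nabla g\|_{L^q}$ for $q\ge2$, see \cite{AS}. Taking $q=\log n$, we obtain
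$$\big\||w_t|_\infty\big\|_{L^q}\le n^{1/q}\max_{e'}\|w_{t,e'}\|_{L^q}\le C\sqrt q\,\|\Xi_t\|_{L^q}.$$
Gronwall's lemma now gives $\|\Xi_t\|_{L^q}\le CN^{-1/2}e^{C\sqrt{\log n}}=o(1)$. The gradient of $Q_t$ has norm at most $C\Xi_t$, so $\Var\,Q_t=o(1)$ by the Poincar\'e inequality.
\end{proof}

Define $\lambda_e(W)=\psi_e''(0)/2\in[0,C]$. Both $\psi_e(y)-\psi_e(0)$ and $\lambda_e(W)y^2$ are non-negative, and they differ by $o(1)|y|^3$. Consequently, uniformly in the functions $g$ with $|g(y)|\le1+y^2$,
\begin{equation}\label{marginal}
\int g(z_e)\,d\pi_W=\int g\,d\rho_{W_e,\lambda_e(W)}+o(1).
\end{equation}
Likewise, if $\tilde W\in\C_L^E$ differs from $W$ only at $e$, then
\begin{equation}\label{swap}
n\big(F(\tilde W)-F(W)\big)=\ell_{\tilde W_e}(\lambda_e(W))-\ell_{W_e}(\lambda_e(W))+o(1).
\end{equation}
We also record that, by (B),
\begin{equation}\label{hess}
\Var_{\pi_W}\Big(\sum_ec_ez_e^2\Big)\le C\sum_ec_e^2.
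\end{equation}

\subsection{A comparison lemma}

We now deform the laws of all the entries at once. The difficulty is that $\lambda(W)$ could drift along the way. The proof is a stability estimate for an approximate Hamilton--Jacobi equation in $n$ variables. Such equations were used for mean-field free energies in \cite{Mou}.

\begin{Lem}\label{compare}
Let $\lambda^*\in[0,C]^E$. Let $(W^t)_{0\le t\le1}$ be a piecewise $C^1$ path in $\C_L^E$ with $|\partial_tW^t_e(y)|\le C(1+y^2)$, and set $s^t=s_{W^t}(\lambda^*)$. Assume that $\|\lambda(W^0)-\lambda^*\|^2\le\veps$, and that
$$\big|\av{\dot s^t\,(\lambda(W)-\lambda^*)}\big|\le\veps\qquad\text{for all $t$ and all }W\in\C_{2L}^E.$$
Then $F(W^t)-\av{\ell_{W^t}(\lambda^*)}$ varies by at most $C\veps+o(1)$ along the path, and $\|\lambda(W^1)-\lambda^*\|^2\le C\veps+o(1)$.
\end{Lem}

\begin{proof}
For $b\in\mathcal B=[-\frac1{4L},\frac1{4L}]^E$, the array $W^t+by^2$ belongs to $\C_{2L}^E$. Set
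$$H_t(b)=F(W^t+by^2)-\av{\ell_{W^t}(\lambda^*)}+\av{b\,s^t}.$$
This function is convex in $b$, and by \eqref{hess} its gradient for the norm $\|\cdot\|$ is $C$-Lipschitz. Write $\lambda=\lambda(W^t+by^2)$. By \eqref{marginal}, the gradient is
$$g_e(t,b)=s^t_e-\int z_e^2\,d\pi_{W^t+by^2}=s_{W_e^t}(\lambda_e^*)-s_{W^t_e}(\lambda_e+b_e)+o(1).$$
On the range considered, $-s'_W$ is the variance of $y^2$ under $\rho_{W,\cdot}$, which is bounded above and away from zero. Hence
\begin{equation}\label{equiv}
C^{-1}\|g(t,b)\|-o(1)\le\|\lambda+b-\lambda^*\|\le C\|g(t,b)\|+o(1).
\end{equation}

Let $\dot\ell=\partial_t\ell_{W^t}$, so that $\dot\ell'(\lambda^*)=-\dot s^t$ and $|\dot\ell''|\le C$. By \eqref{marginal} and Taylor's formula,
\begin{align*}
\partial_tH_t(b)&=\av{\dot\ell(\lambda+b)-\dot\ell(\lambda^*)+b\,\dot s^t}+o(1)\\
&=-\av{\dot s^t(\lambda-\lambda^*)}+O(\|\lambda+b-\lambda^*\|^2)+o(1).
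\end{align*}
Therefore
\begin{equation}\label{HJ}
|\partial_tH_t(b)|\le C\|g(t,b)\|^2+\veps+o(1).
\end{equation}

Let $b_t$ minimize $H_t(b)+A\|b\|^2$ over $\mathcal B$. The coordinates of $g$ are bounded. So we can choose the constant $A$ large enough that $b_t$ is an interior point, and then $g(t,b_t)=-2Ab_t$. Set
$$\Delta(t)=H_t(0)-H_t(b_t)-A\|b_t\|^2.$$
By convexity, $A\|b_t\|^2\le\Delta(t)\le\|g(t,0)\|^2/(4A)$. Since $g(t,\cdot)$ is Lipschitz, the first inequality gives
$$\|g(t,b_t)\|^2+\|g(t,0)\|^2\le C\Delta(t).$$
The second one, with \eqref{equiv}, gives $\Delta(0)\le C\veps+o(1)$. The function $\Delta$ is Lipschitz, and almost everywhere $\Delta'(t)=(\partial_tH_t)(0)-(\partial_tH_t)(b_t)$. By \eqref{HJ} this is at most $C\Delta(t)+2\veps+o(1)$. Thus $\Delta$, and hence $\|g(t,0)\|^2$, is at most $C\veps+o(1)$ on $[0,1]$. Both conclusions follow from \eqref{HJ} and \eqref{equiv} with $b=0$.
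\end{proof}

\begin{Lem}\label{path}
For $W\in\C_L^E$ and $\lambda^*\in[0,C]^E$, there is a path as in Lemma \ref{compare}, with $s^t$ constant, from $W$ to an array of quadratic functions. In particular there is $v\in[L^{-1},L]^E$ such that $\|\lambda(W)-\lambda(v)\|=o(1)$.
\end{Lem}

\begin{proof}
Additive constants play no role, so assume $W_e(0)=0$. Set $W^t_e=(1-t)W_e+c\,y^2/2$. For $c=t/L$ the function $W_e^t-W_e$ is non-increasing in $|y|$, and for $c=tL$ it is non-decreasing. So there is a unique $c=c_e(t)\in[t/L,tL]$ with $s_{W_e^t}(\lambda_e^*)=s_{W_e}(\lambda^*_e)$, and then $W_e^t\in\C_L$. By implicit differentiation, $\dot c_e=2\Cov(W_e,y^2)/\Var(y^2)$ under $\rho_{W_e^t,\lambda_e^*}$, which is bounded. For the last claim, apply Lemma \ref{compare} with $\lambda^*=\lambda(W)$ and $\veps=0$.
\end{proof}

\section{The Gaussian case}\label{Gaussian}

\subsection{Continuity in the variance profile}

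\begin{Pro}\label{graphon}
\begin{enumerate}
\item[(a)] For $v\in\Sk_k$, the sequence $F(v)$ converges as $N\to\infty$.
\item[(b)] For every $\veps>0$ there are $m$ and $\eta>0$ such that, for $N$ large and all $v,\tilde v\in[L^{-1},L]^E$ with $\max_{j\le m}\|v^j-\tilde v^j\|_\square\le\eta$, we have $|F(v)-F(\tilde v)|\le\veps$.
\end{enumerate}
\end{Pro}

\begin{proof}
For a multigraph $\Gamma$ on $\{1,\dots,d\}$, let
$$t(\Gamma,v)=N^{-d}\sum_{i_1,\dots,i_d}\ \prod_{ab\in\Gamma}v_{i_a,i_b},\qquad\text{where }v_{i,i}=0.$$
These densities have properties (a) and (b). For (b) this is the counting lemma, obtained by replacing $v$ by $\tilde v$ on one multiple edge at a time. Call a function of $(N,v)$ \emph{approximable} if, for every $\veps>0$, some fixed linear combination of densities is within $\veps$ of it for all large $N$ and all $v\in[L^{-1},L]^E$.

Fix $\beta\ge0$, and let $a_\beta$ be the mean of $\tr_NV(z_N)$ under the probability measure proportional to $e^{-\beta T}\gamma_v$. We first show that $a_\beta$ is approximable. Following an idea of \cite{GS}, we use the Langevin dynamics. In the coordinates $z_e/\sqrt{v_e}$ the potential has Hessian between $1$ and $C$. The Euler scheme with step $\tau$, written for $z_N$, is $Y^0=0$ and
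$$Y^{j+1}=(1-\tau)Y^j-2\tau\beta\,v\circ V'(Y^j)+\sqrt{2\tau}\,\sqrt v\circ G^j_N.$$
Here $\circ$ is the entrywise product and the $G^j$ are independent GOE matrices. The Wasserstein distance from the law of $\sqrt NY^j$ to the target is at most $C((1-\tau)^j+\sqrt\tau)\sqrt n$, see \cite[Theorem 1]{DK}. So it suffices to show that $\EE\,\tr_NV(Y^j)$ is approximable for fixed $\tau$ and $j$.

Consider a matrix $Y$ produced by the same recursion with $V'$ replaced at each step by a polynomial. The normalized trace of a polynomial in $Y$ is a linear combination of sums
$$N^{-1-d/2}\sum_{i_1,\dots,i_d}\ \prod_{l=1}^d\sqrt{v_{i_l,i_{l+1}}}\,G^{j_l}_{i_l,i_{l+1}}\prod_{(a,b)\in\mathcal A}v_{i_a,i_b},\qquad i_{d+1}=i_1,$$
where $\mathcal A$ is a fixed list of pairs of positions. Apply Wick's formula. Each pairing leaves at most $1+d/2$ free indices, so the expectation is a linear combination of densities up to $O(1/N)$.

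All the Wick terms are non-negative, and they increase when the entries of $v$ are replaced by $L$. Thus $\EE\,\tr_NY^{2l}\le\EE\,\tr_NP(G_N^0,G_N^1,\dots)^{2l}$ for a non-commutative polynomial $P$ with non-negative coefficients, independent of $v$, $l$ and $N$. Hence there is $B$ such that $\limsup_N\sup_v\EE\,\tr_NY^{2l}\le B^{2l}$ for all $l$. By Weierstrass' theorem on $[-B-1,B+1]$, we can therefore find a polynomial $P_1$ making $\limsup_N\sup_v\EE\,\tr_N(V'-P_1)^2(Y)$ as small as we wish, and similarly for $V$.

Each step of the recursion is Lipschitz for the Hilbert--Schmidt norm. By induction on $j$, the matrix $Y^j$ is then a limit of such matrices $Y$, in the sense that $\limsup_N\sup_v\EE\,\tr_N(Y^j-Y)^2$ can be made arbitrarily small. This proves that $a_\beta$ is approximable.

By (B), $\Var\,T\le CN^2$ under all these measures, so $a_\beta$ is uniformly Lipschitz in $\beta$. Hence $F_\beta=N^{-2}\log\int e^{-\beta T}d\gamma_v=-\int_0^\beta a_u\,du$ is approximable. Finally, let $\Psi^*$ be the Legendre transform of $\Psi$. We claim that
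$$N^{-2}\log\int e^{-U}d\gamma_v=\min_{0\le\beta\le\max\Psi'}\{F_\beta+\Psi^*(\beta)\}+o(1).$$
The upper bound follows from $\Psi(a)\ge\beta a-\Psi^*(\beta)$. For the lower bound, choose $\beta$ with $\beta=\Psi'(a_\beta)$, and use Jensen's inequality under the tilted measure together with the bound on $\Var\,T$. The minimum may be restricted to a finite grid with an arbitrarily small error. Properties (a) and (b) follow.
\end{proof}

By Lemma \ref{soft} with $\delta\to0$, part (a) shows that $\G(v)$ exists, which is the first assertion of Theorem \ref{main}. The convergence is locally uniform on $\Sk_k$, because $\log\int_Ke^{-\sum z_e^2/(2v_e)}dz$ is convex in $1/v$.

\subsection{The array $\lambda(W)$ has no fine structure}

\begin{Pro}\label{lowcomp}
For every $\veps>0$ there is $\eta>0$ such that, for $N$ large, all $W\in\C_L^E$ and all $c\in[-1,1]^E$ with $\|c\|_\square\le\eta$, we have $|\av{c\,\lambda(W)}|\le\veps$.
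\end{Pro}

\begin{proof}
By Lemma \ref{path} we may assume that $W$ is Gaussian, with variances $v$. By \eqref{marginal}, the second moments of $\pi_v$ are $(1/v_e+2\lambda_e(v))^{-1}+o(1)$. By \eqref{hess}, they form a Lipschitz function of $1/v$. Hence
\begin{equation}\label{stab}
\|\lambda(v)-\lambda(\tilde v)\|\le C\|v-\tilde v\|+o(1).
\end{equation}

For $q\in[0,1]^E$ and $t\in[0,1]$, let $v^{q,t}$ be the random array with independent entries, equal to $v_e$, $1$ and $2$ with respective probabilities $1-t$, $tq_e$ and $t(1-q_e)$. By \eqref{swap} and \eqref{stab},
\begin{align*}
\frac d{dt}\EE F(v^{q,t})&=\EE\av{\big(q\ell_1+(1-q)\ell_2-\ell_v\big)\big(\lambda(v^{q,t})\big)}+o(1)\\
&=\av{\big(q\ell_1+(1-q)\ell_2-\ell_v\big)\big(\lambda(v)\big)}+O(\sqrt t)+o(1).
\end{align*}
Take $q=(1+c)/2$ and then $q=1/2$, and subtract. With $\phi(\lambda)=\ell_1(\lambda)-\ell_2(\lambda)=\frac12\log\frac{1+4\lambda}{1+2\lambda}$, we get
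$$\EE F(v^{(1+c)/2,t})-\EE F(v^{1/2,t})=\frac t2\av{c\,\phi(\lambda(v))}+O(t^{3/2})+o(1).$$
By Hoeffding's inequality and a union bound, with probability $1-o(1)$ the $j$-th powers of the two random arrays differ by at most $2^j\|c\|_\square+o(1)$ in cut norm. Since $F$ is bounded, Proposition \ref{graphon}(b) shows that the left side is small when $\|c\|_\square$ is small. Choosing first $t$ and then $\eta$, we obtain the claim with $\phi(\lambda(v))$ in place of $\lambda(v)$.

Now choose, by the weak regularity lemma, a partition into a bounded number $k$ of classes such that $c_0=\phi(\lambda(v))-\overline{\phi(\lambda(v))}$ has cut norm at most $\eta$. Then $\|c_0\|^2=\av{c_0\,\phi(\lambda(v))}\le\veps$. As $\phi^{-1}$ is Lipschitz on the relevant interval, $\lambda(v)$ is within $C\sqrt\veps$ of a bounded step array. Thus $|\av{c\,\lambda(v)}|\le C\sqrt\veps+Ck^2\|c\|_\square$ for every $c\in[-1,1]^E$, which proves the proposition.
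\end{proof}

\subsection{Reduction to a block Gaussian matrix}

\begin{Pro}\label{quenched}
Let $\veps>0$ and $k_0\ge1$. There is $k$ such that the following holds for $N$ large. For every $W\in\C_L^E$, every equipartition with $k_0$ classes is refined by one with $k$ classes, which carries step arrays $\lambda\in[0,C]^E$, $s$, and $v\in[L^{-1},L]^E$ satisfying
$$s=\overline{s_W(\lambda)},\qquad\frac1s=\frac1v+2\lambda,$$
\begin{equation}\label{Q}
\big|F(W)-\av{\ell_W(\lambda)+\lambda s}-F(v)-\av{h(s/v)}\big|\le\veps,\qquad\|\hat s-s\|\le\veps.
\end{equation}
Here $\hat s_e=\int z_e^2\,d\pi_v$.
\end{Pro}

\begin{proof}
Let $\veps'>0$. Set $\lambda^1=\lambda(W)$ and $s^1=s_W(\lambda^1)$. By the weak regularity lemma and Proposition \ref{lowcomp}, we can choose the partition so that both $c=\lambda^1-\overline{\lambda^1}$ and $c=s^1-\overline{s^1}$ satisfy
$$|\av{c\,\lambda(\tilde W)}|\le\veps'^2\qquad\text{for all }\tilde W\in\C_{2L}^E.$$
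Set $\lambda=\overline{\lambda^1}$, $s^2=s_W(\lambda)$ and $s=\overline{s^2}$. Then $\|\lambda^1-\lambda\|^2=\av{(\lambda^1-\lambda)\lambda^1}\le\veps'^2$, and so $\|s^2-s^1\|\le C\veps'$. Since $\av{(s-s^2)\lambda}=0$, it follows that
$$\big|\av{(s-s^2)(\lambda(\tilde W)-\lambda)}\big|\le C\veps'\qquad\text{for all }\tilde W\in\C_{2L}^E.$$

We apply Lemma \ref{compare} with $\lambda^*=\lambda$ to a path in two parts. The first is the path of Lemma \ref{path}. The second consists of the quadratic functions $(1/s^t-2\lambda)y^2/2$, where $s^t$ moves linearly from $s^2$ to $s$. It stays in $\C_L^E$, by \eqref{range} and because $\lambda$ is constant on blocks. It ends at the Gaussian array with variances $v$. We obtain
$$F(W)-\av{\ell_W(\lambda)}=F(v)-\av{\ell_v(\lambda)}+O(\veps')+o(1),\qquad\|\lambda(v)-\lambda\|^2\le C\veps'+o(1).$$
Now $-\ell_v(\lambda)=\lambda s+h(s/v)$, and $\|\hat s-s\|\le C\|\lambda(v)-\lambda\|+o(1)$ by \eqref{marginal}. It remains to take $\veps'$ small.
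\end{proof}

\section{The case of unimodal entries}\label{unimodal}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduc}, we assume that the diagonal is zero and that $\nu=\int e^{-W_\sigma}dy\;m(d\sigma)$, with normalized $W_\sigma\in\C_L$. Let $W=(W_{\sigma_e})_{e\in E}$, where the $\sigma_e$ are independent with law $m$. Then $\EE e^{\ell_{W_e}(\lambda)}=e^{\ell(\lambda)}$, and by Lemma \ref{soft},
\begin{equation}\label{annealed}
\PP(X\in K)\le\EE e^{nF(W)}\le e^{3\delta n}\,\PP(X\in K).
\end{equation}
We will use the identity
\begin{equation}\label{hid}
\frac12\log(2\pi v)+\frac s{2v}=h(s/v)+\frac12\log(2\pi es).
\end{equation}

\medskip\noindent\textbf{Upper bound.}
Fix a real number $j<J$ and $\veps\in(0,1)$. Let $k$ be given by Proposition \ref{quenched} with $k_0=1$. Let $\mathcal N$ be the finite set of $s'\in\Sk_k$ whose entries are multiples of $\veps$ not larger than $L+2$. For each $s'\in\mathcal N$, fix $v'\in\Sk_k$ and a symmetric matrix $\lambda'\ge0$ such that
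\begin{equation}\label{choice}
\G(v')+\av{\Lambda(s')-h(s'/v')}\ge j,\qquad\Lambda(s')=-\lambda's'-\ell(\lambda').
\end{equation}

Fix a realization of $W$, and let $\lambda,s,v,\hat s$ be as in Proposition \ref{quenched}. The array $\hat s$ is a step array, by permutation invariance. Round $\max(s,\hat s)+\veps$ upwards to get $s'\in\mathcal N$, so that $\|s'-s\|\le3\veps$.

Let $\mathcal E$ be the set of $z\in(1+2\delta)K$ such that every block average of the $z_e^2$ is within $\veps$ of $\hat s$. By Lemma \ref{soft} and \eqref{hess}, $\pi_v(\mathcal E)\ge1/2$. Bounding the density of $\pi_v$ on $\mathcal E$ and using \eqref{hid}, we get
$$\frac1n\log\mathrm{Leb}(\mathcal E)\ge F(v)+\av{h(s/v)+\tfrac12\log(2\pi es)}-C\veps-o(1).$$
The set $(1+2\delta)^{-1}\mathcal E$ is contained in $K$. On this set the density of $\gamma_{v'}$ is at least $\exp(-n\av{h(s'/v')+\frac12\log(2\pi es')})$. Since $s$ is bounded away from zero, we deduce that
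$$F(v)+\av{h(s/v)}\le\frac1n\log\gamma_{v'}(K)+\av{h(s'/v')}+2\delta+C\veps+o(1).$$

On the other hand, $\lambda$ minimizes the convex function $\av{\ell_W(\cdot)+\cdot\,s}$ among step arrays, because $s=\overline{s_W(\lambda)}$. As $s\le s'$, this gives
$$\av{\ell_W(\lambda)+\lambda s}\le\av{\ell_W(\lambda')+\lambda's'}.$$
Combining the last two displays with \eqref{Q} and \eqref{choice}, we obtain
$$F(W)\le\av{\ell_W(\lambda')-\ell(\lambda')}-j+2\delta+C\veps+o(1).$$
The array $\lambda'$ depends on $W$, but it takes at most $k^N|\mathcal N|$ values. For each fixed value, $\EE e^{n\av{\ell_W(\lambda')-\ell(\lambda')}}=1$. By \eqref{annealed},
$$\limsup_{N\to\infty}\frac1n\log\PP(X\in K)\le-j+2\delta+C\veps.$$
We let $\veps\to0$, then $\delta\to0$ and $j\uparrow J$.

\medskip\noindent\textbf{Lower bound.}
Fix $\tilde s\in\Sk_{k_0}$ with $D(\tilde s)<\infty$, and an equipartition with $k_0$ classes. Constants may now depend on $\tilde s$. For a realization of $W$, let $\lambda,s,v$ be given by Proposition \ref{quenched}. Define step arrays on the refined partition by
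$$u=\log(\tilde s/s),\qquad\lambda'=\lambda e^{-u},\qquad v'=ve^u.$$
Then $\lambda'\tilde s=\lambda s$ and $\tilde s/v'=s/v$. By \eqref{B1}, and by (C) applied to $e^{-U}$,
\begin{align*}
\av{\ell_W(\lambda')}&\le\av{\ell_W(\lambda)}+\av{u\lambda s},\\
F(v')&\le F(v)+\tfrac12\av{u(\hat s/v-1)}\le F(v)-\av{u\lambda s}+C\veps.
\end{align*}
Adding these inequalities and using \eqref{Q}, we find
$$F(W)\ge\av{\ell_W(\lambda')+\lambda'\tilde s}+\Big[\frac1n\log\gamma_{v'}(K)+\av{h(\tilde s/v')}\Big]-C\veps.$$
By \eqref{hid}, the bracket is a convex function of $1/v'$. It is invariant under the permutations which preserve the $k_0$ classes. So it does not increase when $1/v'$ is replaced by its block average for the coarse partition. This average stays in a compact subset of $\Sk_{k_0}$, and the bracket is therefore at least $-D(\tilde s)-o(1)$.

Let $\tilde\lambda\ge0$ be such that $\Lambda(\tilde s)=-\tilde\lambda\tilde s-\ell(\tilde\lambda)$, and set $s^*=-\ell'(\tilde\lambda)$. By optimality, $(\lambda'-\tilde\lambda)(\tilde s-s^*)\ge0$ entrywise. By convexity of $\ell_W$,
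$$\av{\ell_W(\lambda')+\lambda'\tilde s}\ge\av{\ell_W(\tilde\lambda)+\tilde\lambda\tilde s}+\av{(\lambda'-\tilde\lambda)(s^*-s_W(\tilde\lambda))}.$$
Let $\tilde\PP$ be the law with density $e^{n\av{\ell_W(\tilde\lambda)-\ell(\tilde\lambda)}}$ with respect to that of $(\sigma_e)$. Under $\tilde\PP$, the variables $s_{W_e}(\tilde\lambda_e)$ are independent and bounded, with means $s_e^*$. Hence $\|s_W(\tilde\lambda)-s^*\|_\square=o(1)$ with $\tilde\PP$-probability at least $1/2$. The array $\lambda'-\tilde\lambda$ is a bounded step array with $k$ classes. So on this event the last average is $o(1)$, and
$$F(W)\ge\av{\ell_W(\tilde\lambda)-\ell(\tilde\lambda)}-\av{\Lambda(\tilde s)}-D(\tilde s)-C\veps-o(1).$$
Integrating over this event and using \eqref{annealed}, we get
$$\liminf_{N\to\infty}\frac1n\log\PP(X\in K)\ge-\av{\Lambda(\tilde s)}-D(\tilde s)-C\veps-3\delta.$$
We let $\veps\to0$, then $\delta\to0$, and optimize over $\tilde s$.
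\end{proof}

\section{Computation of $J$}\label{comput}

\begin{proof}[Proof of Theorem \ref{explicit}]
We first show that $k=1$ suffices. Let $s\in\Sk_k$ and $s_0=e^{\av{\log s}}$. We have
\begin{equation}\label{theta}
\Lambda(e^t)=\sup_{\theta>0}\{-\theta-\ell(\theta e^{-t})\},
\end{equation}
so the assumption makes $t\mapsto\Lambda(e^t)$ convex. Thus $\av{\Lambda(s)}\ge\Lambda(s_0)$. By (C) and permutation invariance, $\gamma_v(K)$ does not decrease when $\log v$ is replaced by its average over $E$. Hence $\G(as)\ge\G(as_0)$ for every number $a>0$. Taking $v=as$ in the definition of $D(s)$ gives $D(s)\ge D(s_0)$. Therefore
$$J=\inf_{s>0}\{\Lambda(s)+D(s)\}.$$

Next we compute $\G(v)$ for a number $v>0$. By \cite{BG}, the spectral measure of a normalized GOE matrix with off-diagonal variance $v$ satisfies a large deviations principle with speed $N^2/2$ and rate function
$$I_v(\mu)=\frac{m_2(\mu)}{2v}-\Sigma(\mu)+\frac12\log v-\frac34.$$
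It also holds for the Wasserstein distance of order one, since the second moment is exponentially tight. We claim that
$$\G(v)=\inf\Big\{I_v(\mu):\int f\,d\mu\le1\Big\}.$$
The constraint defines a closed set, and by Lemma \ref{reduc} the diagonal may be restored. This gives the inequality $\ge$. Conversely, by (A), $\int e^{-U}d\gamma_v$ is at least the probability that the GOE matrix satisfies $\tr_NV\le1$. The set $\{\mu:\int Vd\mu<1\}$ is open for the Wasserstein distance and contains $\{\mu:\int fd\mu\le1\}$. Lemma \ref{soft} with $\delta\to0$ then gives the inequality $\le$.

It follows that
$$D(s)=\frac12\log s-\frac14+\sup_{v>0}\ \inf_{\int fd\mu\le1}\Big\{\frac{m_2(\mu)-s}{2v}-\Sigma(\mu)\Big\}.$$
The function $-\Sigma$ is convex, and semicircle laws of small radius satisfy the constraints strictly. By Lagrange duality,
\begin{equation}\label{Dconst}
D(s)=\frac12\log s-\frac14-\sup\Big\{\Sigma(\mu):\int f\,d\mu\le1,\ m_2(\mu)\le s\Big\}.
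\end{equation}
By \eqref{mono} and \eqref{theta}, the function $\Lambda(s)+\frac12\log s$ is non-decreasing. For a given $\mu$, the best choice is therefore $s=m_2(\mu)$. This proves the first formula.

Finally, let $f(y)=y^4$, with level $x$. The supremum in \eqref{Dconst} is attained at the equilibrium measure of a potential $ay^2+by^4$ with $a,b\ge0$. Up to dilation, these are the measures
$$\mu_\tau=\big(1+\tau(y^2-1)\big)\mu_{sc},\qquad0\le\tau\le\tfrac13,$$
since twice the Hilbert transform of $\mu_\tau$ equals $(1-3\tau)y+\tau y^3$ on $[-2,2]$. Their second and fourth moments are $1+\tau$ and $2+3\tau$. The expansion $\log|2\cos\theta-2\cos\theta'|=-\sum_{l\ge1}\frac2l\cos l\theta\cos l\theta'$ gives
$$\Sigma(\mu_\tau)=-\frac{(1-\tau)^2}4-\frac{\tau^2}8.$$
The quantity $\frac12\log m_2-\Sigma$ is invariant under dilations, and $\Lambda$ is non-increasing. So it is optimal to dilate $\mu_\tau$ until its fourth moment equals $x$, which yields \eqref{quartic}.
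\end{proof}

\end{document}
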